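\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Jo}{\mathcal J}
\newcommand{\So}{\mathcal S}
\newcommand{\Ko}{\mathcal K}
\newcommand{\Ao}{A^\circ}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{(#1) #2.}\ }

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\title{The Willmore Dirichlet Problem with Large Data:\\
A Maximum Principle, Smooth Solutions, and the Flow of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for the Willmore equation when the boundary lies
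on a sphere or a plane and the prescribed contact angle is acute. For every
smooth domain $\Omega\subset\Sp^2$ and every smooth angle function
$\alpha\colon\partial\Omega\to(-\frac\pi2,\frac\pi2)$ there is a Willmore
immersion $\overline\Omega\to\Sp^3$ with these data, smooth up to the boundary
and without branch points. No smallness, energy or symmetry assumption is made.
The proof rests on a priori estimates obtained from a positive component of the
conformal Gauss map.

For graphs we deduce uniqueness for zero data on every domain, and existence on
convex domains for zero height and any constant slope. We also give smooth data
on the disc that admit no Willmore graph. For arbitrary clamped data, the
Willmore flow develops no curvature singularity as long as it is a graph. For
the data on the disc, every solution acquires a vertical tangent plane in
finite time.
\end{abstract}

\section{Introduction}

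An immersed surface $f\colon\Sigma\to\R^3$ with mean curvature
$H=\kappa_1+\kappa_2$ has Willmore energy
\[
\W(f)=\frac14\int_\Sigma H^2\,d\mu .
\]
The critical points, called \emph{Willmore surfaces}, solve
\begin{align}
\Lo H=0,\qquad \Lo:=\Delta+|\Ao|^2, \label{eq:W}
\end{align}
where $\Ao$ is the trace-free part of the second fundamental form $A$. Equation
\eqref{eq:W} is also the Euler--Lagrange equation of the conformally invariant
integral $\int|\Ao|^2d\mu$. It therefore has the same form in $\Sp^3$, and
stereographic projection preserves its solutions.

For closed surfaces there is a well developed theory of minimizers, starting
with Simon \cite{Simon}, and of the gradient flow, due to Kuwert and Sch\"atzle
\cite{KS}. Boundary value problems were formulated by Nitsche \cite{Nitsche}.
Here a basic obstacle is the lack of a priori estimates: the equation is of
fourth order and has no general maximum principle, and the boundary data are not
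known to bound even the energy of a solution. In this paper we prove such
estimates for a class of large data and use them to construct solutions.

\subsection{The Boundary Value Problems}

Let $\Sigma$ be a compact connected oriented surface with boundary. A
\emph{Dirichlet datum} $d=(\gamma,n)$ consists of an embedding $\gamma$ of
$\partial\Sigma$ into $\R^3$ or $\Sp^3$ and a unit normal field $n$ along
$\gamma$. One looks for an immersion $f$ such that
\begin{align}
\Lo H=0\ \text{ in }\Sigma,\qquad f=\gamma\ \text{ on }\partial\Sigma,\qquad
n\text{ is the inner conormal of }f. \tag{D}\label{D}
\end{align}
For the graph of a function $u$ over a bounded domain $\Omega\subset\R^2$ with
outer normal $\nu$, this becomes
\begin{align}
\Lo H=0\ \text{ in }\Omega,\qquad u=g_0,\quad \partial_\nu u=g_1
\ \text{ on }\partial\Omega. \tag{G}\label{G}
\end{align}
The corresponding Willmore flow is
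\begin{align}
\partial_tu=-\sqrt{1+|\nabla u|^2}\;\Lo H\ \text{ in }\Omega\times(0,T),\qquad
u=g_0,\quad \partial_\nu u=g_1\ \text{ on }\partial\Omega\times(0,T).
\tag{WF}\label{WF}
\end{align}
Throughout, domains are connected and have smooth nonempty boundary, data are
smooth, and solutions are smooth up to the boundary.

The known existence results for \eqref{D} and \eqref{G} are mainly of four
kinds. Small data were treated by Nitsche \cite{Nitsche} and, in low regularity,
by Gulyak \cite{Gu1}. Surfaces of revolution were constructed by Dall'Acqua,
Deckelnick and Grunau \cite{DDG} and by Dall'Acqua, Fr\"ohlich, Grunau and
Schieweck \cite{DFGS}. For general data, Sch\"atzle \cite{Sch} found a solution
in the sphere which may be branched or disconnected. Finally, better solutions
exist when there is a competitor below an energy threshold; see \cite{Sch},
Novaga and Pozzetta \cite{NP}, and Blatt and Schlierf \cite{BS}.

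For graphs with large data, Deckelnick, Grunau and R\"oger \cite{DGR} minimized
a relaxed energy in $BV$; see also \cite{GG}. They expected that extra
conditions on the data are needed to obtain a classical solution, and left these
conditions open. Even for zero data, uniqueness was known only under assumptions
on the domain: it is due to Palmer \cite{Pa2} for discs and to Dall'Acqua
\cite{Da} for strictly star-shaped domains.

Our starting point is the work of Gulyak \cite{Gu2} on \eqref{WF}. It gives
local existence for $C^{1+\alpha}$ initial values, and global existence and
convergence for small data. Blatt and Schlierf \cite{BS} have since developed a
blow-up analysis for the parametric flow with boundary, and proved global
existence in genus zero below an energy threshold.

\subsection{Goals and Methods}

We ask for which large data \eqref{D} has a smooth solution, whether this
solution can be a graph, and what happens to \eqref{WF} when it cannot.

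Let $\Sp^2=\Sp^3\cap\{x_4=0\}$ and let $\Omega\subset\Sp^2$ be a domain with
inner conormal $n_0$. We take $\Sigma=\overline\Omega$, oriented so that the
inclusion has unit normal $N=e_4$. A function $\alpha$ on $\partial\Omega$
defines the datum
\[
d_\alpha:\qquad \gamma(x)=x,\qquad n=\cos\alpha\;n_0+\sin\alpha\;e_4 .
\]
Under stereographic projection from a point of
$\Sp^2\setminus\overline\Omega$, the data with $|\alpha|<\pi/2$ correspond
exactly to the graph data with $g_0=0$ and arbitrary slope $g_1=-\tan\alpha$.
Our main tool is the function
\begin{align}
y:=N_4+\tfrac12x_4H\ \text{ in }\Sp^3,\qquad\text{equivalently}\qquad
y=N_3+\tfrac12x_3H\ \text{ in }\R^3. \label{eq:y}
\end{align}
It is a component of the conformal Gauss map, so it solves $\Lo y=0$ on a
Willmore surface; see Bryant \cite{Br}. The strategy has three parts.
\begin{itemize}
\item[(1)] On the boundary $y=\cos\alpha$, whatever the unknown value of $H$ may
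be. If $y>0$, then $y$ is superharmonic and $y\ge\min\cos\alpha$. Positivity of
$y$ is thus an open and closed condition. We show that it holds for every
Willmore graph with $g_0=0$.
\item[(2)] Positivity bounds the energy by the $L^2$-norm of the curvature on
the boundary. A Pohozaev identity bounds the \emph{square} of this norm by the
energy. Hence both are bounded, and the boundary bound is strong enough to
exclude concentration of curvature.
\item[(3)] The solutions with $y>0$ therefore form a compact set, and a degree
argument along the path $t\alpha$ produces one.
\end{itemize}

Several ingredients have predecessors. For small graphs,
$y\approx1-\frac12(|\nabla u|^2-u\Delta u)$, so (1) is a nonlinear form of
Miranda's maximum principle for biharmonic functions \cite{Mi}. Palmer
\cite{Pa1} related the conformal Gauss map to stability. Our treatment of graphs
is close in spirit to the proof by Bergner and Jakob \cite{BJ} that Willmore
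graphs with $H=0$ on the boundary are minimal. Pohozaev identities for conformal
vector fields appear in \cite{Pa2,Da,BS}. Logarithmic test functions are
standard for stable minimal surfaces \cite{FS}, and the degree argument follows
the scheme of Tomi and Tromba \cite{TT} and White \cite{Wh}.

\subsection{Main Results}

The first theorem is the principal result.

\begin{thm}[Existence for Large Data]\label{thm:main1}
Let $\Omega\subset\Sp^2$ be a domain and let
$\alpha\in C^\infty(\partial\Omega)$ satisfy $|\alpha|<\pi/2$.
\begin{itemize}
\item[(a)] There is a smooth Willmore immersion
$f\colon\overline\Omega\to\Sp^3$ with datum $d_\alpha$ and $y>0$.
\item[(b)] Up to reparametrization, the set of all such immersions is compact
in $C^\infty$.
\item[(c)] Problem \eqref{D} is solvable on $\overline\Omega$ for every datum,
spherical or not, in a $C^\infty$-neighbourhood of $d_\alpha$.
\end{itemize}
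\end{thm}
\begin{proof}
See Theorem~\ref{thm:apriori} and Sec.~\ref{subsec:proof1}.
\end{proof}

In particular, a Jordan curve on a sphere, with any conormal that is nowhere
orthogonal to the sphere, bounds an immersed Willmore disc. Some restriction on
the angle is necessary: one extra full turn of $n$ changes the homotopy class of
the boundary frame, and then there is no immersed disc at all. We do not claim
that the solution is unique, embedded or minimizing. As in \cite{Sch}, the
ambient space is the sphere, so a stereographic image may pass through infinity.

The second theorem concerns graphs. Part (a) removes the assumption on the
domain from \cite{Da} in the graphical case. Parts (b) and (c) address the
question raised in \cite{DGR}.

\begin{thm}[Willmore Graphs]\label{thm:main2}
Let $\Omega\subset\R^2$ be a bounded domain and let $g_0=0$.
\begin{itemize}
\item[(a)] \textbf{(Uniqueness)} If $g_1=0$, then $u=0$ is the only solution of
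\eqref{G}.
\item[(b)] \textbf{(Existence)} If $\Omega$ is convex and $g_1=m$ is any
constant, then \eqref{G} has a solution, and every solution satisfies
$|\nabla u|\le|m|$. The problem remains solvable for all $(g_0,g_1)$ in a
$C^\infty$-neighbourhood of $(0,m)$.
\item[(c)] \textbf{(Non-existence)} If $\Omega$ is a disc, there is a smooth
$g_1$ for which \eqref{G} has no solution. In fact, no Willmore immersion
$\overline\Omega\to\R^3$ with this datum satisfies $N_3\ge0$.
\end{itemize}
\end{thm}
\begin{proof}
See Secs.~\ref{subsec:ab} and \ref{subsec:c}.
\end{proof}

The solutions in (b) satisfy
$\W\ge m^2|\partial\Omega|^2/(4(1+m^2)|\Omega|)$, by the divergence theorem and
the Cauchy--Schwarz inequality. On thin domains they exceed any energy
threshold.

The third theorem describes the flow without any assumption on the size of the
data.

\begin{thm}[The Flow of Graphs]\label{thm:main3}
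Let $\Omega\subset\R^2$ be a bounded domain, let $g_0,g_1$ be arbitrary, and let
$u$ be a solution of \eqref{WF} with maximal existence time $T$.
\begin{itemize}
\item[(a)] If $T<\infty$, the surfaces continue smoothly past $T$ as a Willmore
flow of immersions, and at time $T$ there is a vertical tangent plane at an
interior point.
\item[(b)] If $T=\infty$, then $A$ and all its derivatives are bounded for
$t\ge1$. Every sequence $t_k\to\infty$ has a subsequence along which the graphs
converge smoothly, after reparametrization, to a solution of \eqref{D} in $\R^3$
with $N_3\ge0$. If $g_0=g_1=0$, then $u(\cdot,t)\to0$ in
$C^\infty(\overline\Omega)$.
\item[(c)] For the data of Theorem~\ref{thm:main2}(c), every solution has
$T<\infty$.
\end{itemize}
\end{thm}
\begin{proof}
See Sec.~\ref{sec:flow}.
\end{proof}

\subsection{Outline}

Sec.~\ref{sec:identities} derives the basic identities. Sec.~\ref{sec:apriori}
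contains the a priori estimates and Sec.~\ref{sec:existence} the degree
argument. Graphs are treated in Sec.~\ref{sec:graphs}. The flow is treated in
Sec.~\ref{sec:flow}, the only place where we use \cite{BS}. The Appendix
contains a local regularity lemma and an expansion needed for
Theorem~\ref{thm:main2}(c).

\section{Basic Identities}\label{sec:identities}

Our sign convention is $dN=-df\circ A$. A graph with its upward normal then has
$H=\div(\nabla u/\sqrt{1+|\nabla u|^2})$. The Codazzi equation reads
$\div\Ao=\frac12\nabla H$. Along the boundary, $\tau$ is a unit tangent,
$\nu=-n$ is the outer conormal, and
\begin{align}
a:=\Ao(n,n),\qquad A(n,n)=2a+A(\tau,\tau),\qquad H=2a+2A(\tau,\tau).
\label{eq:a}
\end{align}
The datum determines $A(\tau,\tau)$ and $A(\tau,n)$. Thus $a$ is the only
unknown part of $A$ on the boundary.

Let $z$ denote the coordinate $x_4$ on $\Sp^3$ or $x_3$ on $\R^3$, so that
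$y=\partial_Nz+\frac12zH$. If the ambient metric is multiplied by $\lambda^2$,
then $H$ becomes $\lambda^{-1}(H-2\partial_N\log\lambda)$. Hence
\begin{align}
\partial_Nz+\tfrac12zH\ \text{ is unchanged when $z$ is replaced by
$\lambda z$.} \label{eq:conf}
\end{align}
In particular the two expressions in \eqref{eq:y} correspond under stereographic
projection. The equation $\Lo v=0$ is conformally invariant as well.

\begin{lemma}\label{lem:y}
On a Willmore surface,
\begin{align}
\nabla y=-\Ao\nabla z+\tfrac12z\nabla H,\qquad \Lo y=0. \label{eq:dy}
\end{align}
If the datum is $d_\alpha$, then $y=\cos\alpha$ and
$\partial_ny=-a\sin\alpha$ on the boundary.
\end{lemma}
\begin{proof}
Put $\zeta=\partial_Nz$. Then $\nabla\zeta=-A\nabla z$, which gives the first
formula. The trace-free part of $\nabla^2z$ is $\zeta\Ao$. By the Codazzi
equation,
\[
\Delta y=-|\Ao|^2\zeta+\tfrac12z\Delta H=-|\Ao|^2y+\tfrac12z\Lo H .
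\]
On the boundary $z=0$, $\zeta=\cos\alpha$ and $\nabla z=\sin\alpha\;n$.
\end{proof}

\begin{lemma}[Positive solutions]\label{lem:pos}
Let $v>0$ solve $\Lo v=0$ on a connected immersed surface $M$.
\begin{itemize}
\item[(a)] For every Lipschitz function $\eta$ with compact support,
\begin{align}
\int_M\eta^2|\Ao|^2\le\int_M|\nabla\eta|^2
+\int_{\partial M}\eta^2\,\partial_n\log v. \label{eq:log}
\end{align}
\item[(b)] If $M$ is compact with nonempty boundary, then
$v\ge\min_{\partial M}v$. A solution of $\Lo w=0$ that is nonnegative, or
positive, on $\partial M$ has the same property on $M$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), multiply $-\Delta\log v=|\Ao|^2+|\nabla\log v|^2$ by $\eta^2$,
integrate by parts and use Young's inequality. For (b), note that
$\Delta v\le0$ and $\div(v^2\nabla(w/v))=0$.
\end{proof}

\begin{lemma}[Pohozaev inequality]\label{lem:poho}
Let $M$ be a properly immersed Willmore surface and $V$ an ambient vector field
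with compact support. Put $\varphi=\langle V,N\rangle$, and let $S$ be the
trace-free part of the Lie derivative of the ambient metric along $V$. Then
\begin{align}
\Big|\int_{\partial M}2\Ao(\nu,\nabla\varphi)-\varphi\,\partial_\nu H
+|\Ao|^2\langle V,\nu\rangle\Big|
\le C\int_M|A|^2|S|+|A||DS|. \label{eq:poho}
\end{align}
\end{lemma}
\begin{proof}
Move the surface by the flow of $V$. The derivative of $|\Ao|^2d\mu$ is
\[
\big(2\langle\Ao,\nabla^2\varphi\rangle+H|\Ao|^2\varphi
+\div(|\Ao|^2V^\top)\big)\,d\mu .
\]
After two integrations by parts, using the Codazzi equation and \eqref{eq:W},
its integral is the boundary integral in \eqref{eq:poho}. Alternatively, keep
the surface fixed and pull back the ambient metric. The variation of
$|\Ao|^2d\mu$ is then linear in the variation of the metric and its first
derivatives, with coefficients bounded by $C|A|^2$ and $C|A|$, respectively. By
conformal invariance only the trace-free part $S$ contributes.
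\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

From now on, a reparametrization is a diffeomorphism of $\Sigma$ that fixes the
boundary pointwise. We measure curvature by
\begin{align}
\Lambda(f):=\max_\Sigma\sum_{j=0}^3|\nabla^jA|^{1/(j+1)}, \label{eq:Lambda}
\end{align}
which scales like an inverse length.

\begin{thm}[Compactness]\label{thm:apriori}
Let $\mathcal A\subset C^\infty(\partial\Omega)$ be a compact set of functions
with $|\alpha|<\pi/2$. Let $f_k\colon\overline\Omega\to\Sp^3$ be Willmore
immersions with $y>0$ and data $d_{\alpha_k}$, where $\alpha_k\in\mathcal A$.
Then a subsequence converges smoothly, after reparametrization, to a Willmore
immersion with $y>0$ and datum $d_\alpha$ for some $\alpha\in\mathcal A$.
\end{thm}

\begin{proof}
Let $f$ be any of the $f_k$, and put $E=\int_\Sigma|\Ao|^2$ and
$\Gamma=\partial\Omega$. Constants depend only on $\Omega$ and $\mathcal A$. By
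Lemma~\ref{lem:y} and \eqref{eq:log},
\begin{align}
\int_\Sigma\eta^2|\Ao|^2\le\int_\Sigma|\nabla\eta|^2
-\int_{\partial\Sigma}\eta^2a\tan\alpha. \label{eq:key}
\end{align}

\step{1}{Energy and boundary curvature}
Taking $\eta=1$ gives
\begin{align}
E\le C\|a\|_{L^2(\partial\Sigma)}. \label{eq:E1}
\end{align}
The Gauss curvature is $K=1+\frac14H^2-\frac12|\Ao|^2$, and the datum determines
the geodesic curvature of the boundary. The Gauss--Bonnet theorem therefore
yields
\begin{align}
\int_\Sigma\big(1+|A|^2\big)\le C(1+E). \label{eq:GB}
\end{align}
Since $\Gamma$ is embedded, there is a vector field $V$ on $\Sp^3$ with $V=\nu$
on $\Gamma$ and $\|V\|_{C^2}\le C$. On the boundary,
\[
\varphi=0,\qquad
\partial_\nu\varphi=\langle D_\nu V,N\rangle-2a-A(\tau,\tau),\qquad
|\Ao|^2=2a^2+2A(\tau,n)^2 .
\]
The term containing $\partial_\nu H$ drops out of \eqref{eq:poho}, and the
boundary integrand equals
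\[
-2a^2+2a\big(\langle D_\nu V,N\rangle-A(\tau,\tau)\big)+2A(\tau,n)^2
\le-a^2+C .
\]
With \eqref{eq:GB} we get $\|a\|^2_{L^2(\partial\Sigma)}\le C(1+E)$. Comparison
with \eqref{eq:E1} gives
\begin{align}
\int_\Sigma\big(1+|A|^2\big)+\int_{\partial\Sigma}a^2\le C. \label{eq:energy}
\end{align}

\step{2}{Area ratios}
We use Simon's monotonicity argument \cite{Simon} in $\R^4$. Fix $p\in\Sp^3$ and
$r>0$, and let $Z=(x-p)/\max\{|x-p|,r\}^2$. The tangential divergence of $Z$ is
$2r^{-2}$ in $B_r(p)$ and $2|Z^\perp|^2$ outside. The mean curvature vector in
$\R^4$ satisfies $|\vec H|^2=H^2+4$ and
$|\langle\vec H,Z\rangle|\le|Z^\perp|^2+\frac14|\vec H|^2$. The divergence
theorem gives
\[
r^{-2}\mu\big(f^{-1}(B_r(p))\big)\le\int_\Sigma\big(1+\tfrac14H^2\big)
+\int_\Gamma\frac{|\langle x-p,n\rangle|}{|x-p|^2}.
\]
Let $p'\in\Gamma$ be nearest to $p$ and $\delta=|p-p'|$. For $x\in\Gamma$ we
have $|x-p|\ge\max\{\delta,\frac12|x-p'|\}$ and, as $n$ is normal to $\Gamma$,
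$|\langle x-p,n\rangle|\le\delta+C|x-p'|^2$. The last integral is thus bounded
independently of $p$, and
\begin{align}
\mu\big(f^{-1}(B_r(p))\big)\le Cr^2. \label{eq:area}
\end{align}

\step{3}{No concentration}
For $r<1/4$, let $\eta$ equal $1$ on $B_r(p)$, vanish outside
$B_{\sqrt r}(p)$, and be affine in $\log|x-p|$ in between. Summing
\eqref{eq:area} over dyadic annuli gives
$\int|\nabla\eta|^2\le C/|\log r|$. The length of
$\Gamma\cap B_{\sqrt r}(p)$ is at most $C\sqrt r$. By \eqref{eq:key},
\eqref{eq:energy} and the Cauchy--Schwarz inequality,
\begin{align}
\int_{f^{-1}(B_r(p))}|\Ao|^2\le\frac C{|\log r|}+Cr^{1/4}
\qquad\text{for all }p\in\Sp^3. \label{eq:noconc}
\end{align}
This includes points on or near $\Gamma$.

\step{4}{Curvature bound}
Suppose that $\Lambda_k=\Lambda(f_k)\to\infty$ along a subsequence, with the
maximum attained at $q_k$. Dilate $\Sp^3$ by $\Lambda_k$. By
Lemma~\ref{lem:reg}, the dilated surfaces are locally graphs of a fixed size
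with uniform bounds on all derivatives. By \eqref{eq:noconc} and scale
invariance, $\Ao\to0$ in $L^2$ on the intrinsic ball of radius $20$ about $q_k$.
By interpolation, $\Ao$ and all its derivatives tend to zero uniformly on the
closed ball $D_k$ of radius $10$.

The Codazzi equation now gives $\nabla^jA\to0$ on $D_k$ for $j\ge1$. Since the
sum in \eqref{eq:Lambda} equals $1$ at $q_k$, we get $|A|\to1$ uniformly on
$D_k$. So both principal curvatures tend to $1/\sqrt2$, up to a common sign, and
$K\to1/2$.

On the boundary, $|A(\tau,\tau)|\le C/\Lambda_k$. Hence $D_k$ contains no
boundary point for large $k$. A shortest path from $q_k$ to $\partial\Sigma$
then begins with a minimizing geodesic of length $10$ along which $K\ge1/4$. By
the Bonnet--Myers argument such a geodesic has length at most $2\pi$. This
contradiction shows that $\Lambda(f_k)$ is bounded.

\step{5}{Convergence}
By Lemma~\ref{lem:reg} and \eqref{eq:energy}, the surfaces are covered by a
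bounded number of graphs with uniform $C^j$-bounds for every $j$. The usual
compactness argument for immersions \cite{La} gives a subsequence that converges
smoothly after composition with diffeomorphisms. Their boundary values converge,
because $f_k$ is the inclusion on $\partial\Sigma$. After a correction in a
collar we may therefore assume that they fix the boundary. Finally,
$y\ge\min\cos\alpha_k$ by Lemma~\ref{lem:pos}(b), so $y>0$ in the limit.
\end{proof}

\section{Existence}\label{sec:existence}

\subsection{A Continuation Principle}

Let $f$ be a Willmore immersion. The derivative of $\Lo H$ under a variation
with normal component $\varphi$ is $\Jo\varphi$, for an operator $\Jo$ with the
same principal part as $\Delta^2$. As the Hessian of $\int|\Ao|^2$, it is
formally self-adjoint, so $\Jo-\Delta^2$ has order at most two. It is a Fredholm
operator of index zero from
\[
X:=\{\varphi\in C^{4,1/2}(\Sigma):\ \varphi=\partial_\nu\varphi=0
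\text{ on }\partial\Sigma\}
\]
to $C^{0,1/2}(\Sigma)$; see \cite{ADN}. We call $f$ \emph{nondegenerate} if this
operator is invertible.

For a smooth family of data $(d_p)_{p\in\R^m}$ in $\Sp^3$ and $P\subset\R^m$,
let $\So(P)$ be the set of pairs $(p,[f])$, where $p\in P$ and $[f]$ is a
solution of \eqref{D} with datum $d_p$, up to reparametrization. It carries the
quotient of the $C^\infty$-topology. Let $\pi(p,[f])=p$.

\begin{lemma}[Continuation]\label{lem:cont}
Let $(d_t)_{t\in\R}$ be a smooth family of data and let $\Ko$ be a compact,
relatively open subset of $\So([0,1])$. Suppose that $\Ko$ has exactly one
element over $t=0$ and that this element is nondegenerate. Then $\Ko$ has an
element over $t=1$. Moreover, every neighbourhood of $\Ko$ in $\So(\R)$ has
elements over all $t$ close to $1$.
\end{lemma}

\begin{proof}
\emph{Idea of the proof.} We add finitely many parameters to make the solution
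space a manifold near $\Ko$, and use the mod $2$ degree of $\pi$.

\step{1}{Charts}
Consider any smooth family $(d_p)$. If $f_k\to f$ and
$f_k\circ\sigma_k\to\tilde f$, the reparametrizations $\sigma_k$ are isometries
between convergent metrics. So they subconverge to some $\sigma$ with
$f\circ\sigma=\tilde f$. If $\tilde f=f$, then $\sigma$ is an isometry fixing
$\partial\Sigma$, hence the identity. Thus $\So(\R^m)$ is Hausdorff, and two
representatives of one class that are both close to $f$ differ by a
reparametrization close to the identity.

Fix $(p_0,[f])$. By modifying $f$ in a collar, choose immersions $f_p$ with
datum $d_p$ that depend smoothly on $p$ near $p_0$, with $f_{p_0}=f$. For small
$\varphi\in X$ put
\[
f_{p,\varphi}=\cos\varphi\;f_p+\sin\varphi\;N_{f_p},\qquad
F(p,\varphi)=(\Lo H)(f_{p,\varphi})\in C^{0,1/2}(\Sigma).
\]
By projection along the normals of a slight extension of $f_p$, every immersion
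close to $f$ with datum $d_p$ has exactly one reparametrization of this form. By
Schauder theory the zeros of $F$ are smooth, and on them the $C^{4,1/2}$- and
$C^\infty$-topologies agree. Hence $F^{-1}(0)$ is locally homeomorphic to
$\So(\R^m)$. Since $F$ is a smooth Fredholm map, $\So(\R^m)$ is locally compact.

Call a solution \emph{regular} if $DF$ is onto there. This condition is open. It
does not depend on the chart, because $DF$ is $\Jo$ applied to the normal
component of the variation. Near a regular point, the implicit function theorem
describes the solutions by $m$ parameters. By elliptic regularity they are
jointly smooth in these parameters and the point of $\Sigma$, so changes of
chart are smooth. The regular points thus form a smooth $m$-manifold on which
$\pi$ is smooth.

\step{2}{Additional parameters}
Let $0\ne\varphi\in X$ satisfy $\Jo\varphi=0$. For every smooth $\psi$,
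\begin{align}
\int_\Sigma\varphi\,\Jo\psi=\int_{\partial\Sigma}
\big(\Delta\varphi\;\partial_\nu\psi-\psi\,\partial_\nu\Delta\varphi\big).
\label{eq:green}
\end{align}
The functions $\Delta\varphi$ and $\partial_\nu\Delta\varphi$ cannot both vanish
identically on $\partial\Sigma$. Otherwise $\varphi$ would extend by zero to a
solution on a larger surface. In isothermal coordinates this solution satisfies
$|\Delta^2\varphi|\le C\sum_{j\le3}|D^j\varphi|$. By Protter's theorem
\cite{Pr}, a solution of this inequality that vanishes on an open set vanishes
identically.

For an ambient vector field $V$ and $\psi=\langle V,N\rangle$, the boundary
values of $\psi$ and $\partial_\nu\psi$ can be prescribed freely, since the
boundary curve is embedded. By \eqref{eq:green}, finitely many such $\Jo\psi$
span a complement of $\Jo(X)$. Given vector fields $V_1,\dots,V_l$, let
$d_{t,s}$ be the image of $d_t$ under the time-one flow of $\sum s_jV_j$, acting
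on the curve and its tangent half-planes. By compactness we can choose the $V_j$
so that all points of $\Ko$ are regular in $\So(\R^{1+l})$.

\step{3}{Degree}
Let $I=[0,1]\times\{0\}$. Choose an open neighbourhood $U$ of $\Ko$ in
$\So(\R^{1+l})$ that consists of regular points, has compact closure, and
satisfies $\overline U\cap\pi^{-1}(I)=\Ko$. It can be taken arbitrarily small.
The compact set $\pi(\partial U)$ misses $I$, and hence misses a connected open
neighbourhood $P$ of $I$. Then
\[
\pi\colon U\cap\pi^{-1}(P)\to P
\]
is a proper smooth map between manifolds of equal dimension. By nondegeneracy,
$(0,0)$ is a regular value with exactly one preimage. So the mod $2$ degree is
one and the map is onto. Both assertions follow.
\end{proof}

\subsection{Proof of the Existence Theorem}\label{subsec:proof1}

\begin{lemma}[Zero angle]\label{lem:zero}
Up to reparametrization, the inclusion of $\overline\Omega$ is the only Willmore
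immersion of $\overline\Omega$ with datum $d_\alpha$, $\alpha\equiv0$, and
$y>0$. It is nondegenerate.
\end{lemma}
\begin{proof}
Inequality \eqref{eq:key} with $\eta=1$ gives $\Ao=0$. Hence $f$ maps into a
round sphere. This sphere is tangent to $\Sp^2$ along a curve, so it is $\Sp^2$.
Thus $f$ is an orientation preserving local diffeomorphism into $\Sp^2$ which is
the identity on $\partial\Omega$. For some integer $k\ge0$, it covers $\Omega$
exactly $k+1$ times and $\Sp^2\setminus\overline\Omega$ exactly $k$ times. By
Gauss--Bonnet its area equals that of $\Omega$, so $k=0$. As $f$ is open in the
interior, no interior point is mapped to $\partial\Omega$. Hence $f$ is a
reparametrization.

Nondegeneracy is invariant under stereographic projection. On a flat bounded
domain $\Jo=\Delta^2$, which is invertible on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Part (b) is contained in Theorem~\ref{thm:apriori}. Take a smooth function
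$\chi\colon\R\to[0,1]$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$, and
consider the data $d_{\chi(t)\alpha}$. The set
\begin{align}
\Ko=\{(t,[f])\in\So([0,1]):\ y>0\text{ on }\overline\Omega\} \label{eq:K}
\end{align}
is relatively open, and it is compact by Theorem~\ref{thm:apriori}.
Lemmas~\ref{lem:zero} and \ref{lem:cont} give (a).

Suppose that (c) fails, so that there are data $d^k\to d_\alpha$ without
solution. Choose bump functions $\chi_k$ with disjoint supports in $(1,\infty)$
and $\chi_k(1+1/k)=1$. After passing to a sufficiently rapidly convergent
subsequence, $d_\alpha+\sum_k\chi_k(t)(d^k-d_\alpha)$ is smooth in $t$.
Projecting the curve to $\Sp^3$ and orthonormalizing the conormal turns it into
a family of data, which we use for $t\ge1$. This family equals $d^k$ at
$t=1+1/k$, contradicting the last assertion of Lemma~\ref{lem:cont}.
\end{proof}

\section{Willmore Graphs}\label{sec:graphs}

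\subsection{A Maximum Principle}

Since limits of graphs may have vertical tangent planes, we work in a slightly
larger class. In this subsection $M$ is a connected, properly immersed Willmore
surface in $\R^3$ with
\begin{align}
N_3\ge0\ \text{ on }M,\qquad N_3>0\ \text{ on }\partial M. \label{eq:weak}
\end{align}
Both $y$ and $H$ solve $\Lo v=0$. Where $H=0$ we have $y=N_3\ge0$, so $y+iH$
omits the negative real axis. We can therefore write
\[
y+iH=\rho e^{i\theta},\qquad \theta\in(-\pi,\pi),
\]
with $\theta$ smooth on $\{\rho>0\}$. The smooth vector field
$J=y\nabla H-H\nabla y$ is divergence free, and $J=\rho^2\nabla\theta$ on
$\{\rho>0\}$.

\begin{lemma}\label{lem:theta}
Assume \eqref{eq:weak}.
\begin{itemize}
\item[(a)] Let $G\in C^1([-\pi,\pi])$ satisfy $G(\theta)=0$ on $\partial M$, and
let $\eta$ be Lipschitz with compact support. Then
\begin{align}
\int_{\{\rho>0\}}\eta^2G'(\theta)\rho^2|\nabla\theta|^2
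=-2\int_{\{\rho>0\}}\eta\,G(\theta)\langle J,\nabla\eta\rangle.
\label{eq:theta}
\end{align}
\item[(b)] If $J=0$ on a nonempty open subset of $\{\rho>0\}$, then either
$H\equiv0$, or there is a constant $c$ such that
\begin{align}
(x_3-c)H=-2N_3\quad\text{on }M. \label{eq:deg}
\end{align}
In the second case $c$ is a regular value of $x_3$. Each component of
$\{x_3=c\}$ is a full straight line in the interior of $M$, along which $A=0$
and $N$ is constant and horizontal.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Test $\div J=0$ with
$\eta^2G(\theta)\min\{1,(\rho/\varepsilon-1)^+\}$. On the support of $\eta$, the
quantities $|\nabla\rho|$ and $\rho|\nabla\theta|$ are bounded. The term in
which the last factor is differentiated is therefore bounded by a constant times
the area of $\{\varepsilon<\rho<2\varepsilon\}\cap\operatorname{supp}\eta$. This
area tends to zero with $\varepsilon$.

(b) A nontrivial linear combination of $y$ and $H$ vanishes on an open set, and
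hence on $M$ by unique continuation. So $H\equiv0$ or $y\equiv\frac c2H$, which
is \eqref{eq:deg}. Suppose \eqref{eq:deg} holds. At a point with $x_3=c$ we have
$N_3=0$. The point is thus interior, $|\nabla x_3|=1$ there, and
$A\nabla x_3=-\nabla N_3=0$ because $N_3$ is minimal. Differentiating
$y=\frac c2H$ and using \eqref{eq:dy} gives $\Ao\nabla x_3=0$. Together these
imply $A=0$. So $N$ is constant along each level curve. The curve is orthogonal
to both $N$ and $e_3$, hence straight, and it is a full line by properness.
\end{proof}

\begin{thm}[Maximum principle]\label{thm:max}
Let $M$ be compact with $\partial M\neq\emptyset$. Assume \eqref{eq:weak} and
$x_3=0$ on $\partial M$. Then
\[
N_3+\tfrac12x_3H\ \ge\ \min_{\partial M}N_3>0\qquad\text{on }M.
\]
\end{thm}
\begin{proof}
On the boundary $y=N_3>0$, so $|\theta|<\pi/2$ there. Apply \eqref{eq:theta}
with $\eta=1$ and a function $G$ that vanishes on $[-\pi/2,\pi/2]$ and has
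$G'>0$ elsewhere. This gives $J=0$ on $\{y<0\}$.

Suppose this set is nonempty, and apply Lemma~\ref{lem:theta}(b). If $H\equiv0$,
then $y=N_3\ge0$. If \eqref{eq:deg} holds, then $x_3\ne c$ everywhere, because a
compact surface contains no line. So $c-x_3$ has the sign of $c$, and
$y=\frac c2H=cN_3/(c-x_3)\ge0$. Both cases are contradictory. Hence $y\ge0$, so
$y$ is superharmonic and attains its minimum on the boundary.
\end{proof}

\subsection{Uniqueness and Existence}\label{subsec:ab}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(a) and (b)]
Part (a) follows from Theorem~\ref{thm:max} and Lemma~\ref{lem:zero}. For (b),
we may replace $u$ by $-u$ and assume that $m=-\tan\alpha$ with
$0\le\alpha<\pi/2$.

\step{1}{Gradient estimate}
Let $u$ be a solution. By (a) we may assume $\alpha>0$. Theorem~\ref{thm:max}
gives $y\ge\cos\alpha$, with equality on the whole boundary. Hence
$\partial_ny\ge0$ there, and $a\le0$ by Lemma~\ref{lem:y}. If $\kappa\ge0$ is
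the curvature of $\partial\Omega$, then $A(\tau,\tau)=-\kappa\sin\alpha$. By
\eqref{eq:a}, $H\le0$ on the boundary. Lemma~\ref{lem:pos}(b) gives $H\le0$
everywhere. Then $\Delta x_3=HN_3\le0$, so $u\ge0$. Consequently
\[
(1+|\nabla u|^2)^{-1/2}=N_3=y-\tfrac12uH\ \ge\ y\ \ge\ \cos\alpha,
\]
which is $|\nabla u|\le|m|$.

\step{2}{Continuation}
Identify $\Sp^3$ with $\R^3\cup\{\infty\}$. Let $\Ko'$ consist of those elements
of the set \eqref{eq:K} that avoid $\infty$ and satisfy $N_3>0$. For such an
immersion, the vertical projection is an orientation preserving local
diffeomorphism that is the identity on $\partial\Omega$. By a degree count it is
a diffeomorphism onto $\overline\Omega$, so the immersion is a graph.

The set $\Ko'$ is open in $\Ko$. It is also closed, because Step 1 bounds the
slopes and heights of its elements uniformly. It contains the flat solution over
$t=0$, so Lemma~\ref{lem:cont} provides a graph over $t=1$. The statement on
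nearby data follows as in Theorem~\ref{thm:main1}(c), using the neighbourhood of
$\Ko'$ formed by the solutions that avoid $\infty$ and have $N_3>0$.
\end{proof}

\subsection{Non-Existence on the Disc}\label{subsec:c}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(c)]
\emph{Idea of the proof.} We take data close to those of a hemisphere. The a
priori estimates leave only one candidate for a graph, and a third-order
expansion shows that this candidate overhangs.

We work in $\R^3\cup\{\infty\}$. Let $\Gamma$ be the $x_1$-axis together with
$\infty$. It bounds the two discs
\[
\Omega=\{x_3=0,\ x_2>0\},\qquad\Omega'=\{x_2=0,\ x_3>0\},
\]
which we identify by a rotation about $\Gamma$. Prescribe along $\Gamma$ the
conormal
\begin{align}
n=\sin\beta\;e_2+\cos\beta\;e_3,\qquad\beta=\varepsilon b+\delta,\qquad
b(x_1)=\frac{2x_1^4}{(1+x_1^2)^2}. \label{eq:beta}
\end{align}
The function $b$ is smooth on $\Gamma$, also at $\infty$. This datum has angle
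$\pi/2-\beta$ with respect to $\Omega$ and angle $\beta$ with respect to
$\Omega'$. Let $y$ and $y'$ be the functions \eqref{eq:y} associated with
$\Omega$ and $\Omega'$. Both solve $\Lo v=0$, with boundary values $\sin\beta$
and $\cos\beta$. The letter $N$ refers to the orientation associated with
$\Omega$, so $N=\sin\beta\,e_3-\cos\beta\,e_2$ on $\Gamma$.

\step{1}{The candidate}
For small $(\varepsilon,\delta)$ there is exactly one Willmore disc
$f_{\varepsilon,\delta}$ with this datum and $y'>0$, and it depends smoothly on
$(\varepsilon,\delta)$. Indeed, by Theorem~\ref{thm:apriori} and
Lemma~\ref{lem:zero}, all such discs converge to $\Omega'$ as
$(\varepsilon,\delta)\to0$. Since $\Omega'$ is nondegenerate, the implicit
function theorem applies.

\step{2}{The overhang}
Near the origin $f_{\varepsilon,0}$ is a graph $x_2=w(x_1,x_3)$, and $N$ is a
positive multiple of $(\partial_1w,-1,\partial_3w)$. By Lemma~\ref{lem:cubic} we
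can fix a small $\varepsilon>0$ such that
\[
w(0,x_3)=c_2x_3^2+c_3x_3^3+O(x_3^4),\qquad c_3>0.
\]
For $q\in\{x_3=0\}$ let $V_q=|x-q|^2e_3-2x_3(x-q)$. At the points of the surface
with $x_1=0$,
\[
\big\langle V_0,(\partial_1w,-1,\partial_3w)\big\rangle
=2x_3w-x_3^2\,\partial_3w+w^2\,\partial_3w=-c_3x_3^4+O(x_3^5).
\]
So $\langle V_0,N\rangle<0$ at some interior point. By continuity we can fix a
small $\delta>0$ such that $\langle V_q,N\rangle<0$ somewhere on
$f_{\varepsilon,\delta}$, where $q=(0,-\delta,0)$.

\step{3}{Conclusion}
The inversion $I(x)=(x-q)/|x-q|^2$ preserves the upper half-space, maps $\Omega$
onto a bounded round disc, and maps $V_q$ to $e_3$. As $0<\beta<\pi/2$, it turns
\eqref{eq:beta} into the smooth graph datum $g_0=0$,
$g_1=-\cot\beta\circ I^{-1}$.

Suppose that a Willmore disc in $\R^3$ has this datum and $N_3\ge0$. By
Theorem~\ref{thm:max} it carries a positive solution of $\Lo v=0$, and so does
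its preimage under $I$. On the preimage, Lemma~\ref{lem:pos}(b) gives $y'>0$. By
Step 1 the preimage is $f_{\varepsilon,\delta}$. But $N_3\ge0$ means
$\langle V_q,N\rangle\ge0$ on $f_{\varepsilon,\delta}$, contrary to Step 2.
A similarity transfers the example to any disc.
\end{proof}

\section{The Willmore Flow of Graphs}\label{sec:flow}

We use the following result of Blatt and Schlierf
\cite[Theorem~1.5 and Proposition~1.6]{BS}. Their normalization of the flow
differs from ours by a constant factor in time.

\begin{thm}[Blatt--Schlierf]\label{thm:BS}
Let $f\colon\Sigma\times[0,T^*)\to\R^3$ be a maximal smooth Willmore flow with
normal velocity and fixed Dirichlet datum. Suppose that $T^*<\infty$ or that $A$
is unbounded. Then, for some $t_j\nearrow T^*$, suitable translates and
dilations of $f(t_j)$ converge in the pointed smooth sense to a complete,
connected, properly immersed Willmore surface $M$. It satisfies $A\not\equiv0$
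and $\int_M|A|^2<\infty$, and has finite area density at infinity. Either
$\partial M=\emptyset$, or $\partial M$ is a straight line along which the
conormal is constant and $H=0$.
\end{thm}

For entire graphs, the next lemma is the Bernstein theorem of Chen and Lamm
\cite{CL}. We also have to allow a boundary and vertical tangent planes.

\begin{lemma}\label{lem:liouville}
No such blow-up $M$ arises from a sequence of graphs with fixed data $g_0,g_1$.
\end{lemma}
\begin{proof}
Such a limit satisfies \eqref{eq:weak}, and its area in $B_R$ is at most $CR^2$
for $R\ge1$. Let $\eta_R$ be a smooth ambient cutoff that equals $1$ on $B_R$,
vanishes outside $B_{R^2}$, and satisfies
$|x||D\eta_R|+|x|^2|D^2\eta_R|\le C/\log R$. Then
$\int_M|\nabla\eta_R|^2\to0$ as $R\to\infty$.

\step{1}{The field $J$ vanishes}
Since $\rho^2\le C(1+(1+|x|^2)H^2)$ and $H\in L^2$, we also have
$\int_M\rho^2|\nabla\eta_R|^2\to0$. On $\partial M$ we have $H=0$ and thus
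$\theta=0$. So \eqref{eq:theta} with $G(\theta)=\theta$ gives
\[
\int_{\{\rho>0\}}\eta_R^2\rho^2|\nabla\theta|^2
\le4\pi^2\int_M\rho^2|\nabla\eta_R|^2\to0 .
\]
Hence $J\equiv0$. By Lemma~\ref{lem:theta}(b), either $H\equiv0$ or
\eqref{eq:deg} holds.

\step{2}{The case $H\equiv0$}
Now $y=N_3\ge0$ solves $\Lo y=0$. If $N_3\equiv0$, the unit vector $\nabla x_3$
lies in the kernel of the trace-free tensor $A$, so $A\equiv0$. Otherwise
$N_3>0$ by the strong maximum principle. On $\partial M$ we have $A\tau=0$ and
$H=0$, hence $A=0$ and $\partial_nN_3=0$. Then \eqref{eq:log} with $v=N_3$ and
$\eta=\eta_R$ again gives $A\equiv0$. This is a contradiction.

\step{3}{The case \eqref{eq:deg} with $H\not\equiv0$}
Here $\partial M=\emptyset$, since $H=0$ and $N_3>0$ are incompatible with
\eqref{eq:deg}. After a reflection if necessary, $\{x_3>c\}$ has a component
$D$. On $D$ we have $H\le0$ and $\Delta H\ge0$. By the strong maximum principle
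and unique continuation, $H<0$ and therefore $N_3>0$ on $D$. If $D=M$, then
\eqref{eq:log} with $v=-H$ makes $M$ a round sphere, contrary to $N_3\ge0$. So
$\partial D$ is a nonempty union of lines $\ell$ as in
Lemma~\ref{lem:theta}(b). By Hopf's lemma, $\partial_\nu H>0$ on each of them.

The vertical projection is injective on $D$. Otherwise two disjoint small discs
in $D$ would project diffeomorphically onto neighbourhoods of one point, and the
same would hold for the approximating graphs. The projection of $D$ cannot meet
the projection of $\ell$, since points of $D$ close to $\ell$ would then violate
injectivity. Hence $D$ lies strictly on one side of the vertical plane through
$\ell$. As $N_3>0$ on $D$, the constant normal along $\ell$ points to the other
side. Fixing a point $o$ of $D$, we conclude that
$\langle x-o,N\rangle>0$ on all of $\partial D$.

Apply Lemma~\ref{lem:poho} on $\overline D$ with $V=\eta_R\,(x-o)$. Dilations
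are conformal, so $S$ is supported in $R\le|x|\le R^2$ and
$|S|+|x||DS|\le C/\log R$. Since $A=0$ on $\partial D$,
\[
\int_{\partial D}\eta_R\,\langle x-o,N\rangle\,\partial_\nu H
\le\frac C{\log R}\int_{\{R\le|x|\le R^2\}}\Big(|A|^2+\frac{|A|}{|x|}\Big)
\le\frac C{\sqrt{\log R}} .
\]
The left side stays above a positive constant as $R\to\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Fix $t_0\in(0,T)$. Since $\partial_tu=0$ on the boundary, the graphs for
$t\ge t_0$ can be reparametrized as a Willmore flow with normal velocity. Extend
it to a maximal flow $f$ with existence time $T^*\ge T$.

\step{1}{Finite time}
Let $T<\infty$. Theorem~\ref{thm:BS} and Lemma~\ref{lem:liouville} exclude
$T^*=T$. At time $T$ we have $N_3\ge0$. If $N_3$ were positive, the surfaces
would remain graphs beyond $T$. So $N_3$ has a zero, which is interior because
the normal is fixed along the boundary. This proves (a).

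\step{2}{Infinite time}
Let $T=\infty$. The same two results show that $A$ is bounded. Suppose that
$\Lambda(f(t))$ is unbounded. Choose times $t_k\to\infty$ at which it attains
its maximum $\Lambda_k\to\infty$ over $[t_0,t_k]$, and rescale parabolically by
$\Lambda_k$. Lemma~\ref{lem:reg} bounds all derivatives of the rescaled
curvature at time $t_k$, while this curvature tends to zero uniformly. By
interpolation the rescaled value of $\Lambda$ tends to zero, although it equals
$1$. So $\Lambda$ is bounded, and Lemma~\ref{lem:reg} bounds every $\nabla^jA$.

By \cite{DGR}, the area and height of a graph are bounded in terms of its
boundary values and its Willmore energy. The energy decreases along the flow. As
in Step 5 of Theorem~\ref{thm:apriori}, the surfaces therefore subconverge
smoothly along every sequence $t_k\to\infty$. The function
$t\mapsto\int|\Lo H|^2$ is integrable by the energy identity and has bounded
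derivative, so it tends to zero. All limits thus solve \eqref{D} and satisfy
$N_3\ge0$.

\step{3}{Special data}
For zero data, Theorem~\ref{thm:max} and Lemma~\ref{lem:zero} show that the only
possible limit is the flat domain. This completes (b). For the data of
Theorem~\ref{thm:main2}(c) there is no possible limit, which proves (c).
\end{proof}

\section{Appendix}

\begin{lemma}[Local regularity]\label{lem:reg}
Fix a $C^\infty$-compact set of Dirichlet data, and let $d$ be a dilation of one
of them by a factor at least $1$. Let $f$ be either a Willmore immersion in the
correspondingly dilated sphere, or a Willmore flow in $\R^3$ on the time
interval $[-1,0]$, with datum $d$ and $\Lambda\le1$. Then there are $r_0>0$ and
$C_j$, depending only on the compact set, such that (at time $0$) every
intrinsic ball of radius $r_0$ lies in a graph with $C^j$-norm at most $C_j$ for
all $j$. The domain of the graph is a disc, or a disc cut along a uniformly
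smooth arc through its centre.
\end{lemma}
\begin{proof}
In the spherical case we first project stereographically from the antipode of
the point considered. This preserves the equation and distorts the unit ball
about that point by a uniformly controlled amount.

The boundary curves have tubular neighbourhoods of uniform size. The bound on
$A$ therefore gives graphs $v$ of uniform size and small slope over tangent
planes, which near the boundary we centre at boundary points. The bound on
$\Lambda$ controls $v$ in $C^5$. It also controls the velocity and its gradient,
so the representation persists over a fixed domain for a uniform time.

The function $v$ solves a uniformly parabolic equation
\[
\partial_tv+\sum_{|\sigma|=4}a_\sigma(\nabla v)D^\sigma v
=R(\nabla v,D^2v,D^3v)
\]
with smooth $a_\sigma$ and $R$; see \cite[Sec.~2]{Gu2}. Along the arc, $v$ and
$\nabla v$ are given by the datum. The equation bounds $\partial_tv$ and
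$\partial_t\nabla v$. By interpolation, the spatial derivatives of $v$ up to
order three are uniformly H\"older continuous in space and time. The local
Schauder estimates for the clamped problem \cite{ADN,So}, applied repeatedly on
smaller domains, bound all derivatives.
\end{proof}

\begin{lemma}[The cubic term]\label{lem:cubic}
Write the surface $f_{\varepsilon,0}$ of Sec.~\ref{subsec:c} near the origin as
$x_2=w(x_1,x_3)$. Then $w(0,x_3)=c_2x_3^2+c_3x_3^3+O(x_3^4)$, where
$c_3=k_0\varepsilon^3+O(\varepsilon^4)$ with $k_0>0$.
\end{lemma}
\begin{proof}
We use a conformal model in which the equation has a simple form.

\step{1}{Graphs over the hyperbolic plane}
Write $x_3+ix_2=re^{i\psi}$. Dividing the Euclidean metric by $r^2$ turns the
complement of $\Gamma$ into $\Hy^2\times\Sp^1$, with $\Hy^2=\{(x_1,r):r>0\}$.
For small $\varepsilon$ the surface is a graph $\psi=v(x_1,r)$ with boundary
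values $\varepsilon b$. The function $v$ is smooth on the closed disc
$\overline{\Hy^2}$, jointly with $\varepsilon$. Indeed, $\tan v=w/x_3$ and $w$
vanishes for $x_3=0$. Near $\infty$ the same argument applies after the
inversion $x\mapsto x/|x|^2$, which preserves $\psi$ and acts isometrically on
$\Hy^2$.

In the rest of the proof, $\nabla$, $\div$, $\Delta$ and norms are hyperbolic.
Put
\[
Q=\sqrt{1+|\nabla v|^2},\qquad 2h=\div(\nabla v/Q),
\]
so that $2h$ is the mean curvature in $\Hy^2\times\Sp^1$. Near the origin
$h/r^2$ is smooth up to $r=0$, where it equals
$\frac12(\partial_1^2v+\partial_r^2v)$. Likewise $h$ vanishes to second order
along the whole boundary circle. Since $b(0)=b''(0)=0$, we have
\[
v(0,r)=c_2r+c_3r^2+O(r^3),\qquad c_3=(h/r^2)(0,0).
\]
As $x_3=r\cos v$ and $w=r\sin v$, these are also the coefficients of $w(0,x_3)$.

\step{2}{Expansion}
Apply Lemma~\ref{lem:y} to the coordinates $x_3$ and $x_2$, and use
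\eqref{eq:conf} with $\lambda=1/r$. This shows that $(h+i/Q)e^{iv}$ is
annihilated by $\Lo$. Its squared modulus is $\rho^2=Q^{-2}+h^2$, and its
argument is $\theta=v-\arctan(Qh)$ up to a constant. Hence $\rho^2$ times the
surface gradient of $\theta$ is divergence free on the surface, that is,
\[
\div\Big(\rho^2Q\big(\nabla\theta
-Q^{-2}\langle\nabla v,\nabla\theta\rangle\nabla v\big)\Big)=0 .
\]
This equation is odd in $v$. Let $v_j$ and $h_j$ be the coefficients of
$\varepsilon^j$ in $v$ and $h$. For $j=1,2$ we get $\Delta(v_j-h_j)=0$ and
$2h_j=\Delta v_j$, so $\Delta h_j=2h_j$. Since $h_j$ vanishes on the boundary,
$h_j=0$. Thus $v_1$ is the harmonic extension of $b$, and $v_2=0$.

The vector field above is now
$Q^{-3}\nabla v-\varepsilon^3\nabla h_3+O(\varepsilon^4)$. With
$B=\div(|\nabla v_1|^2\nabla v_1)$, the third order gives
$\Delta v_3-\frac32B-\Delta h_3=0$ and $2h_3=\Delta v_3-\frac12B$. Therefore
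\begin{align}
2h_3-\Delta h_3=B,\qquad k_0=(h_3/r^2)(0,0). \label{eq:h3}
\end{align}

\step{3}{Green's formula}
The function $P=r/(x_1^2+r^2)$ satisfies $\Delta P^2=2P^2$. Multiply
\eqref{eq:h3} by $P^2$ and integrate outside a small half-disc about the origin.
Both $h_3$ and $P^2$ vanish to second order on the rest of the boundary, so only
the half-circle contributes on the left. As its radius tends to zero, this
contribution tends to $4k_0\int_0^\pi\sin^4\phi\,d\phi=\frac{3\pi}2k_0$. On the
right we integrate by parts once, and the boundary term tends to zero. So
\[
\frac{3\pi}2k_0=-\int_{\Hy^2}|\nabla v_1|^2\langle\nabla v_1,\nabla P^2\rangle .
\]

\step{4}{The sign}
We evaluate this integral after the inversion, which turns $P$ into $r$ and $b$
into $2/(1+x_1^2)^2$. With $\zeta=x_1+ir$, the harmonic extension is
\[
v_1=\operatorname{Re}\Big(\frac1{1-i\zeta}+\frac1{(1-i\zeta)^2}\Big)
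=\operatorname{Re}\int_0^\infty(1+\xi)e^{-\xi}e^{i\xi\zeta}\,d\xi .
\]
Let $\omega(\xi)=\xi(1+\xi)e^{-\xi}$ and
$\Phi(\zeta)=\int_0^\infty\omega(\xi)e^{i\xi\zeta}d\xi$. Then
$\partial_rv_1=-\operatorname{Re}\Phi$ and $|\nabla v_1|^2=r^2|\Phi|^2$. By
Plancherel's theorem in $x_1$,
\begin{align*}
\frac{3\pi}2k_0
&=2\operatorname{Re}\int_0^\infty\!\!\int_\R r^3\,\Phi^2\,\overline\Phi
\,dx_1\,dr\\
&=4\pi\int_0^\infty\!\!\int_0^\infty\!\!\int_0^\infty
r^3e^{-2(\xi+\xi')r}\,\omega(\xi)\,\omega(\xi')\,\omega(\xi+\xi')
\,d\xi\,d\xi'\,dr>0. \qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{DFGS11}

\bibitem[ADN59]{ADN} S.~Agmon, A.~Douglis, L.~Nirenberg, Estimates near the
boundary for solutions of elliptic partial differential equations satisfying
general boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959).

\bibitem[BJ14]{BJ} M.~Bergner, R.~Jakob, Sufficient conditions for Willmore
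immersions in $\R^3$ to be minimal surfaces, \emph{Ann. Global Anal. Geom.} 45
(2014).

\bibitem[BS26]{BS} S.~Blatt, M.~Schlierf, A new localization approach for
Willmore flows: Asymptotic analysis for the Dirichlet problem,
arXiv:2610.26602.

\bibitem[Bry84]{Br} R.~Bryant, A duality theorem for Willmore surfaces,
\emph{J. Differential Geom.} 20 (1984).

\bibitem[CL13]{CL} J.~Chen, T.~Lamm, A Bernstein type theorem for entire
Willmore graphs, \emph{J. Geom. Anal.} 23 (2013).

\bibitem[Dal12]{Da} A.~Dall'Acqua, Uniqueness for the homogeneous Dirichlet
Willmore boundary value problem, \emph{Ann. Global Anal. Geom.} 42 (2012).

\bibitem[DDG08]{DDG} A.~Dall'Acqua, K.~Deckelnick, H.-Ch.~Grunau, Classical
solutions to the Dirichlet problem for Willmore surfaces of revolution,
\emph{Adv. Calc. Var.} 1 (2008).

\bibitem[DFGS11]{DFGS} A.~Dall'Acqua, S.~Fr\"ohlich, H.-Ch.~Grunau,
F.~Schieweck, Symmetric Willmore surfaces of revolution satisfying arbitrary
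Dirichlet boundary data, \emph{Adv. Calc. Var.} 4 (2011).

\bibitem[DGR17]{DGR} K.~Deckelnick, H.-Ch.~Grunau, M.~R\"oger, Minimising a
relaxed Willmore functional for graphs subject to boundary conditions,
\emph{Interfaces Free Bound.} 19 (2017).

\bibitem[FCS80]{FS} D.~Fischer-Colbrie, R.~Schoen, The structure of complete
stable minimal surfaces in 3-manifolds of non-negative scalar curvature,
\emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem[GG26]{GG} H.-Ch.~Grunau, B.~Gulyak, Regular curves, singular graphs:
Cantor parts and the relaxed Willmore energy, arXiv:2607.12899.

\bibitem[Gul25]{Gu1} B.~Gulyak, Graphical Willmore problems with low-regularity
boundary and Dirichlet data, arXiv:2509.21018.

\bibitem[Gul26]{Gu2} B.~Gulyak, The Willmore flow of graphs with boundary data:
Low-regularity initial data and global convergence, arXiv preprint, March 2026.

\bibitem[KS04]{KS} E.~Kuwert, R.~Sch\"atzle, Removability of point
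singularities of Willmore surfaces, \emph{Ann. of Math.} 160 (2004).

\bibitem[Lan85]{La} J.~Langer, A compactness theorem for surfaces with
$L_p$-bounded second fundamental form, \emph{Math. Ann.} 270 (1985).

\bibitem[Mir48]{Mi} C.~Miranda, Formule di maggiorazione e teorema di esistenza
per le funzioni biarmoniche di due variabili, \emph{Giorn. Mat. Battaglini} 78
(1948).

\bibitem[Nit93]{Nitsche} J.~C.~C.~Nitsche, Boundary value problems for
variational integrals involving surface curvatures, \emph{Quart. Appl. Math.}
51 (1993).

\bibitem[NP20]{NP} M.~Novaga, M.~Pozzetta, Connected surfaces with boundary
minimizing the Willmore energy, \emph{Math. Eng.} 2 (2020).

\bibitem[Pal91]{Pa1} B.~Palmer, The conformal Gauss map and the stability of
Willmore surfaces, \emph{Ann. Global Anal. Geom.} 9 (1991).

\bibitem[Pal00]{Pa2} B.~Palmer, Uniqueness theorems for Willmore surfaces with
fixed and free boundaries, \emph{Indiana Univ. Math. J.} 49 (2000).

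\bibitem[Pro60]{Pr} M.~H.~Protter, Unique continuation for elliptic equations,
\emph{Trans. Amer. Math. Soc.} 95 (1960).

\bibitem[Sch10]{Sch} R.~Sch\"atzle, The Willmore boundary problem, \emph{Calc.
Var. Partial Differential Equations} 37 (2010).

\bibitem[Sim93]{Simon} L.~Simon, Existence of surfaces minimizing the Willmore
functional, \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem[Sol65]{So} V.~A.~Solonnikov, On boundary value problems for linear
parabolic systems of differential equations of general form, \emph{Trudy Mat.
Inst. Steklov} 83 (1965).

\bibitem[TT78]{TT} F.~Tomi, A.~J.~Tromba, Extreme curves bound embedded minimal
surfaces of the type of the disc, \emph{Math. Z.} 158 (1978).

\bibitem[Whi87]{Wh} B.~White, The space of $m$-dimensional surfaces that are
stationary for a parametric elliptic functional, \emph{Indiana Univ. Math. J.}
36 (1987).

\end{thebibliography}
\end{document}
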